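\documentclass[10pt]{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}

\def\K{{\cal K}}
\def\LL{{\cal L}}
\def\HH{{\cal H}}
\def\V{{\cal V}}
\def\OO{{\cal O}}
\def\ev{{\rm ev}}
\def\Mod{{\rm Mod}}
\def\PMod{{\rm PMod}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
{\parindent0cm\parskip4pt
\begin{center}
\bf\large
ON VASSILIEV CLASSES THAT VANISH ON THE SPACE OF KNOTS
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
By Kontsevich's theorem every non-zero rational weight system belongs to a
non-zero knot invariant. We prove that the corresponding statement for the
higher cohomology of the space of long knots in $\R^3$ is false. The Vassiliev
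classes of order $\leq n$, taken in all cohomological degrees, form a space of
dimension at least $n!/7^n$ for large~$n$. Their image in the cohomology of the
space of knots has dimension at most $C^n n!/(\log n)^n$. So almost all
Vassiliev classes vanish on every family of classical knots. Both estimates use
the grading by eigenvalues of cabling.
\end{abstract}

\section*{Introduction}

Vassiliev's spectral sequence (\cite{Vas}) describes cohomology classes of the
space of knots, in all degrees, by means of diagrams. In degree zero no
information is lost on the way from diagrams to knots: this is Kontsevich's
theorem (\cite{Kon}, \cite{BN}). It is the reason why the diagrams of Vogel
(\cite{Vog}) and Lieberum (\cite{Lie}), which no semisimple Lie algebra detects,
lead to new knot invariants. For long knots in $\R^d$ with $d\geq 4$ the same
holds in every degree (\cite{LTV}). For $d=3$ the spectral sequence still
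degenerates over~$\Q$ (\cite{Mo1}, \cite{Son}, \cite{Mo2}), so all the predicted
classes exist. But degeneration does not show that they are non-zero on the
space of knots. Individual classes of degree one have been tested on explicit
loops of knots (see \cite{Sak}, \cite{Mrt}, and for recent work on such classes
\cite{Zha}, \cite{Coc}). To my knowledge the general question has remained open.

We show that almost all of these classes are zero. A formula of Turchin
(\cite{Tu2}) implies that one eigenspace of cabling already contains factorially
many of them. On the other hand, by work of Hatcher and Budney (\cite{Hat},
\cite{Bu2}) the homology of the space of knots is spanned by families in which
the companions of a satellite knot are rotated. We describe the values of a
Vassiliev class on these families by trees of Chinese characters. The main point
is a relation, coming from the circle action on a cable space, that ties
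together the numbers of legs of neighbouring Chinese characters. It leaves too
few trees. As in \cite{Lie}, we pass from cabling to numbers of legs by the
result of Kricker, Spence and Aitchison (\cite{KSA}).

\section{The Main Result}

Chains, homology and cohomology have coefficients in $\Q$. We refer to \cite{BN}
for chord diagrams, Chinese characters and the relations (4T), (STU), (AS) and
(IHX).

We use the description of Vassiliev classes by the calculus of embeddings
(\cite{Wei}, \cite{Si2}, \cite{Vol}). For an open set $U\subset\R$ that contains
$(-\infty,0]\cup[1,\infty)$, let $K(U)$ be the space of embeddings of $U$ into
the interior of $\R\times D^2$ that are given by $t\mapsto(t,0)$ outside
$[0,1]$. Then $\K=K(\R)$ is the space of long knots. Let $|U|$ be the number of
bounded components of~$U$. Let $\OO_m$ be the poset of those $U$ that have two
unbounded components and satisfy $|U|\leq m$. For a contravariant functor $X$
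from open sets to spaces put
$$
T_mX=\holim_{U\in\OO_m}C_*(X(U)),
$$
and $T_mX=0$ for $m<0$. Restriction defines maps $C_*(X(\R))\to T_mX$. The space
of {\em Vassiliev classes} of degree $j$ and its evaluation map are
$$
\HH^j=\colim_m H_j(T_mK)^*,\qquad \ev:\HH^j\longrightarrow H^j(\K).
$$
The classes of {\em order} $\leq n$ form the image $\HH_n^j$ of
$H_j(T_{2n-j}K)^*$ in $\HH^j$. We put $\HH_n=\bigoplus_j\HH_n^j$ and
$\V_n=\ev(\HH_n)$.

Let us recall why these are the usual notions. The tower $T_mK$ has a spectral
sequence whose term $E_1^{-p,q}$ is the normalized part of
$H^q({\rm Conf}_p(\R^3)\times(S^2)^p)$ (\cite{Si2}). This term is zero unless
$q=2n$ and $0\leq p\leq 2n$. In particular $\HH_n^j=0$ unless $0\leq j\leq 2n$.
The space
$$
E(n)=\bigoplus_p E_2^{-p,2n}
$$
is the part of order $n$ of the first term of Vassiliev's spectral sequence
(\cite{Tu1}). Its summand with $p=2n$ consists of the weight systems of
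degree~$n$. We have $\HH_n/\HH_{n-1}\cong E(n)$ (see Lemma~\ref{degen}). In
degree zero, $\ev$ is an isomorphism from $\HH_n^0$ onto the space of Vassiliev
invariants of order $\leq n$ (\cite{Vol}).

\begin{theorem}\label{main}
There is a constant $C$ such that for all sufficiently large $n$
$$
\dim\HH_n\geq\frac{n!}{7^n}
\qquad\mbox{and}\qquad
\dim\V_n\leq\frac{C^n\,n!}{(\log n)^n}.
$$
In particular $\ev$ is not injective, and $\dim\V_n/\dim\HH_n$ tends to zero
faster than any exponential function of~$n$.
\end{theorem}

The proof is a dimension count. It does not exhibit a particular class in the
kernel, and it does not determine the first degree $j\geq1$ in which there is
one. In terms of diagrams the theorem has the following consequence.

\begin{coro}
The natural surjection $E(n)\to\V_n/\V_{n-1}$, which is bijective in
cohomological degree zero, has a non-zero kernel for infinitely many~$n$.
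\end{coro}
{\bf Proof:}
Otherwise $\dim\HH_n-\dim\V_n$ would be bounded. $\Box$

Section~2 proves the first inequality of Theorem~\ref{main}. Sections~3 to~6
prove the second one.

\section{A Lower Bound from the Cabling Grading}

Replace $K(U)$ by the homotopy fiber of its map to the space of immersions. This
gives a second spectral sequence $\overline{E}$, in which the factors $S^2$ are
absent (\cite{Si1}), and a morphism $E\to\overline{E}$. Moriya (\cite{Mo1}) and
Songhafouo Tsopm\'en\'e (\cite{Son}) proved that $\overline{E}$ degenerates at
the second term. The next lemma is known (compare \cite{Tu1}, \cite{Mo2}). We
include the short argument.

\begin{lemma}\label{degen}
The spectral sequence $E$ degenerates at the second term, and
$2\dim\HH_n\geq\dim\overline{E}(n)$.
\end{lemma}
{\bf Proof:}
Both spectral sequences exist for long knots in $\R^d$. For odd $d$ their second
terms do not depend on $d$, except that $q=2n$ becomes $q=(d-1)n$. For $d\geq5$
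they converge to the cohomology of the space $\K_d$ of long knots and of
$\K_d\times\Omega^2S^{d-1}$, and the morphism is induced by the projection
(\cite{Si1}, \cite{Si2}). If $d$ is large compared with $n$, then the parts of
order $0,\ldots,n$ lie in ranges of degrees far from each other and from the
remaining parts. So they are equal to the cohomology in these ranges. It follows
that $E_2\to\overline{E}_2$ is injective. It also follows that
$\overline{E}_2\cong E_2\otimes H^*(\Omega^2S^{d-1})$, where the last factor has
a polynomial generator of order~$1$ and an exterior generator of order~$2$.

Now return to $d=3$. A spectral sequence that injects into a degenerate one is
degenerate. Hence $\dim\HH_n=\sum_{i\leq n}\dim E(i)$, and
$\dim\overline{E}(n)=\dim\HH_n+\dim\HH_{n-2}$. $\Box$

The space $\overline{E}(n)$ is the direct sum of subspaces $\overline{E}(n,k)$.
This Hodge decomposition extends the decomposition of weight systems into
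eigenspaces of cabling. Let $\chi_{n,k}$ be the Euler characteristic of
$\overline{E}(n,k)$, and let $M_l(y)=\frac1l\sum_{d\mid l}\mu(d)y^{l/d}$, where
$\mu$ is the M\"obius function. The following formula is proved in \cite{Tu2}.
Each factor stands for its asymptotic expansion as $u\to+0$.

\begin{theorem}[Turchin]\label{turchin}
$$
\sum_{n,k}\chi_{n,k}\,x^ku^n=\prod_{l\geq1}
\frac{\Gamma\bigl(M_l(1/u)-M_l(x)\bigr)}
{(lu^l)^{M_l(x)}\;\Gamma\bigl(M_l(1/u)\bigr)}.
$$
\end{theorem}

For $x=1$ the product is $1/(1-u)$. So the second grading is needed in order to
see that $\overline{E}(n)$ is large.

\begin{prop}\label{lower}
For all sufficiently large $n$ we have $\dim\HH_n\geq n!/7^n$.
\end{prop}
{\bf Proof:}
Put $f_l=lu^lM_l(1/u)=\sum_{d\mid l}\mu(d)u^{l-l/d}$. We differentiate the
formula of Theorem~\ref{turchin} at $x=0$ and insert Stirling's series for
$\Gamma'/\Gamma$. With the Bernoulli numbers $B_{2i}$ we obtain
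$$
\sum_n\chi_{n,1}u^n=\sum_{l\geq1}\frac{\mu(l)}{l}
\left(-\log f_l+\frac{lu^l}{2f_l}
+\sum_{i\geq1}\frac{B_{2i}}{2i}\Bigl(\frac{lu^l}{f_l}\Bigr)^{2i}\right).
$$
Let $n$ be even. The term $l=1$ contributes $B_n/n$ to $\chi_{n,1}$, and
$|B_n|\geq2\,n!/(2\pi)^n$. Among the terms with $l\geq2$, only those with
$l\leq2n$ and $2il\leq n$ contribute. For them
$|B_{2i}|\leq(2i)!\leq(n/2)!$. On the circle $|u|=1/4$ we have
$|f_l-1|\leq1/3$ and $|lu^l/f_l|\leq1$. By Cauchy's estimate these terms
contribute $O(n^24^n(n/2)!)$ in total. Thus
$|\chi_{n,1}|\geq(n-1)!/(2\pi)^n$ for large even~$n$. Since $2\pi<7$ and
$\HH_{n-1}\subset\HH_n$, Lemma~\ref{degen} gives the assertion. $\Box$

\section{Cycles Coming from Satellites}

We need framed knots. Let $L(U)$ be the space of embeddings
$U\times D^2\to\R\times D^2$ that preserve the orientation and are the identity
outside $[0,1]\times D^2$. Restriction to the core is a natural transformation
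$L\to K$. Together with the framing number it gives an equivalence of
$\LL=L(\R)$ with $\K\times\Z$. We use two kinds of operations on $\LL$ (compare
\cite{Bu3}).

{\em Satellites.} Fix disjoint cylinders $Z_1,\ldots,Z_r$ in the interior of
$[0,1]\times D^2$, each identified with $[0,1]\times D^2$ preserving the
orientation. A {\em pattern} with $r\geq0$ inputs is an element $P\in\LL$ with
{\em even} framing number that misses the lateral boundaries of the~$Z_i$. After
an isotopy, $P$ crosses the cylinders in straight strands, with each disc
$P(\{t\}\times D^2)$ at constant height. Given $J_1,\ldots,J_r\in\LL$, we apply
$J_i$ to the part of $P$ in $Z_i$ and get $P(J_1,\ldots,J_r)\in\LL$. So $P$ acts
as a multilinear operation on $H_*(\LL)$. Composites of such operations are
again given by patterns.

{\em Rotation.} For an open subset $V$ of $S^1=\R\cup\{\infty\}$ let $M(V)$ be
the space of orientation preserving embeddings $V\times D^2\to S^3$. Closing up
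long knots gives natural weak equivalences
\begin{equation}\label{close}
L(U)\longrightarrow M(U\cup\{\infty\})/SO(4).
\end{equation}
The circle acts on $M(S^1)$ by rotating the parameter. Multiplication by its
fundamental class defines the Fox-Hatcher operator
$F:H_j(\LL)\to H_{j+1}(\LL)$.

Consider a rooted tree with $j$ edges. At each vertex $v$ choose a pattern
$P_v$ whose inputs correspond to the children $c_1,\ldots,c_r$ of~$v$, and
define recursively
$$
z_v=P_v(Fz_{c_1},\ldots,Fz_{c_r}).
$$
We call the class in $H_j(\LL)$ obtained at the root a {\em tree class}, and we
use the same name for its image in $H_j(\K)$. Renumbering the children and the
inputs changes it at most by a sign.

Tree classes have a simple description in terms of diffeomorphisms. By
\cite{Hat} the component of a knot with exterior $X$ is an Eilenberg-MacLane
space with fundamental group $\pi=\pi_0{\rm Diff}(X\ {\rm rel}\ \partial X)$.
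For a torus $T\subset X$ and $\gamma\in H_1(T;\Z)$, the {\em twist} along $T$ in
direction $\gamma$ is the map $(y,t)\mapsto(y+t\gamma,t)$ on a collar
$T\times[0,1]$ directed away from the knot. It is additive in~$\gamma$. Twists
along $j$ disjoint tori define a homomorphism $\Z^j\to\pi$, and hence a class in
$H_j(\pi)$, called their abelian cycle. It is multilinear in the directions.

The rotation of a framed knot has as monodromy the twist along $\partial X$ in
the direction of the framing. A satellite operation extends diffeomorphisms of
the exteriors of the $J_i$ by the identity. Therefore, up to a sign convention,
{\em a tree class is the abelian cycle of the twists along the $j$ companion
tori in the directions of their framings.}

\begin{prop}\label{span}
The tree classes of trees with $j$ edges span $H_j(\K)$.
\end{prop}
{\bf Proof:}
We use the description of $\pi$ by the Jaco-Shalen-Johannson decomposition of
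$X$ (\cite{Hat}, \cite{Bu2}). The pieces are hyperbolic manifolds, torus knot
exteriors, cable spaces, and products $S^1\times\Sigma$ with planar
surfaces~$\Sigma$. Let $A$ be the direct sum of the groups $H_1(T;\Z)$ over
$\partial X$ and the tori of the decomposition. Let $\Mod(\Sigma)$ be the
mapping class group of $\Sigma$ relative to its boundary, and let
$\PMod(\Sigma)$ be its quotient by the boundary twists. The homomorphism
$$
A\times\prod_\Sigma\Mod(\Sigma)\longrightarrow\pi
$$
has an image $\pi'$ of finite index, and its kernel projects trivially to each
$\PMod(\Sigma)$.

Since $\Sigma$ is planar, $\Mod(\Sigma)$ is the product of $\PMod(\Sigma)$ and a
free abelian group. So the map onto $\pi'$ is the product of the identity of
$\prod\PMod(\Sigma)$ and a surjection of abelian groups. It is thus surjective
in rational homology, and so is $\pi'\to\pi$ by the transfer. The group
$\Mod(\Sigma)$ is a framed pure braid group, and its homology is spanned by
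abelian cycles of Dehn twists along disjoint curves (\cite{Coh}). The product of
such a Dehn twist with $S^1$ is a twist along a torus. Hence $H_j(\pi)$ is
spanned by abelian cycles of twists along $j$ disjoint incompressible tori,
where parallel tori are allowed.

Each of these tori bounds a knot exterior in $X$, with meridian $\mu$ and
preferred longitude~$\lambda$. By multilinearity we may assume that every
direction is $\lambda$ or $\lambda+2\mu$, so that it is an even framing. These
knot exteriors and $X$ form a rooted tree under inclusion. At each vertex, the
knot is the splice of the knots of its children with a link whose components
corresponding to the children form an unlink (\cite{Bu1}). Thickening disjoint
discs spanned by this unlink gives the cylinders of a pattern. We compensate for
the framings of the children by twisting the strands in the cylinders. This
presents the abelian cycle as a tree class. $\Box$

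Let $\theta$ be the pattern with one input that adds $2$ to the framing number.
Let $\Psi$ be the $(2,1)$-cable, framed by the torus on which it lies. Its
framing number is $2$, so $\Psi$ is a pattern.

\begin{lemma}\label{rel}
The following identities hold on tree classes:
\begin{eqnarray}
2\,F\Psi&=&3\,\Psi F+\Psi\theta^{-1}F\theta,\label{R1}\\
\theta^2F-2\,\theta F\theta+F\theta^2&=&0.\label{R2}
\end{eqnarray}
\end{lemma}
{\bf Proof:}
Let $J$ be the knot of a tree class. Let $T$ be the boundary of its exterior,
$\mu$ its meridian and $\lambda$ its framing. The operator
$\theta^{-q}F\theta^q$ adjoins to the abelian cycle the twist along $T$ in
direction $\lambda+2q\mu$. This direction is an affine function of $q$, which
gives Formula~(\ref{R2}).

The exterior of $\Psi(J)$ is the union of the exterior of $J$ and a cable space.
The cable space has a circle action whose orbits are the framing curves on the
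outer boundary and have class $2\lambda+\mu$ on~$T$. By means of this action the
twist along the outer boundary in the direction of the orbits is isotopic to the
twist along $T$ in direction $2\lambda+\mu$. Formula~(\ref{R1}) now follows from
$2(2\lambda+\mu)=3\lambda+(\lambda+2\mu)$. $\Box$

\section{The Level of a Cycle}

We say that $z\in H_*(\LL)$ has {\em level} $\geq p$ if its image in
$H_*(T_{p-1}L)$ is zero. For $p\leq0$ this is no condition. The elements of
$\HH_n^j$ vanish on classes of level $\geq2n-j+1$.

Call $U\in\OO_m$ {\em small} if its components meet $[0,1]$ in intervals shorter
than a given $\varepsilon>0$. By \cite{Wei}, Theorem~3.9 and Section~10, the
homotopy limit $T_m$ may be taken over the small sets only. In each of the
following proofs we choose $\varepsilon$ as small as necessary.

A {\em singular pattern} may have transversal double points outside the
cylinders. As usual, it stands for the alternating sum of its resolutions.

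\begin{lemma}\label{sat}
Let $P$ be a singular pattern with $s$ double points, and let $z_i$ have level
$\geq p_i$. Then $P(z_1,\ldots,z_r)$ has level $\geq2s+\sum p_i$.
\end{lemma}
{\bf Proof:}
We may assume $p_i\geq0$. Let the index $\nu$ run through the inputs and the
double points. For a double point put $p_\nu=2$ and $z_\nu=[1]-[-1]$. Fix
$m<\sum p_\nu$. For a small $U\in\OO_m$ we define spaces $Y_\nu(U)$ and numbers
$b_\nu$ as follows.

For an input $i$ let $U_i$ be the union of a fixed small element of $\OO_0$ and
the set of heights at which $U$ passes through~$Z_i$. Put $Y_i(U)=L(U_i)$ and
$b_i=|U_i|$. At a double point, the two resolutions are joined by a family of
immersions with parameter in $[-1,1]$ that moves one short arc across another.
If $U$ meets both arcs, put $Y_\nu(U)=\{\pm1\}$ and $b_\nu=2$. Otherwise put
$Y_\nu(U)=[-1,1]$ and $b_\nu=0$. For $U=\R$ put $U_i=\R$.

The satellite construction defines maps $\prod Y_\nu(U)\to L(U)$ that are
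natural in~$U$. A bounded component of a small set $U$ meets at most one of the
short arcs and of the passages through the cylinders, and an unbounded component
meets none. Hence $\sum b_\nu\leq m$.

Each complex $C_*(Y_\nu(U))$ maps to a tower of complexes $Y_\nu^a(U)$
$(a\geq0)$, naturally in $U$, and this map is a quasi-isomorphism for
$a\geq b_\nu$. For an input we take the homotopy limit of $C_*(L(V))$ over all
$V\in\OO_a$ with $V\subset U_i$. For a double point we take $C_*([-1,1])$ if
$a<2$, and $C_*(Y_\nu(U))$ if $a\geq2$. Put
$$
G(U)=\holim_{\sum a_\nu\leq m}\ \bigotimes_\nu Y_\nu^{a_\nu}(U).
$$
For small $U$ the map $\bigotimes C_*(Y_\nu(U))\to G(U)$ is a quasi-isomorphism.
Indeed, up to quasi-isomorphism the diagram is pulled back along the retraction
$a\mapsto\min(a,b)$ onto $\{a\mid a\leq b\}$. This retraction is adjoint to the
inclusion, so the homotopy limit is the value at~$b$.

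It is therefore enough to show that $\bigotimes z_\nu$ is zero in the homology
of $G(\R)$. Replace the towers $Y_\nu^a(\R)$ by towers of surjections. Then
$z_\nu$ is represented in $Y_\nu^m(\R)$ by a cycle whose image in $Y_\nu^a(\R)$
is zero for all $a<p_\nu$. Since $\sum a_\nu\leq m$ implies $a_\nu<p_\nu$ for
some $\nu$, the tensor product of these cycles maps to zero in every term of the
diagram. $\Box$

\begin{lemma}\label{rot}
If $z$ has level $\geq p$, then $Fz$ has level $\geq p-1$.
\end{lemma}
{\bf Proof:}
Put $m=p-1$. Let $T_mM$ be the homotopy limit of $C_*(M(V))$ over the disjoint
unions $V\subset S^1$ of at most $m$ open intervals. We may again use short
intervals only. The union of such a set $V\cap\R$ with a fixed small element of
$\OO_0$ lies in $\OO_m$. So the image of $z$ in $H_*(M(S^1))$ vanishes in
$T_mM$.

The functor $M$ is defined on the topological category of all oriented
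$1$-manifolds and embeddings. Hence $T_mM$ has a model on which the circle acts,
and $C_*(M(S^1))\to T_mM$ is equivariant (\cite{BW}). Thus $[S^1]\cdot z$ also
vanishes in $T_mM$. For $U\in\OO_{m-1}$ the set $U\cup\{\infty\}$ consists of at
most $m$ intervals. By~(\ref{close}) we obtain a map from $H_*(T_mM)$ to
$H_*(T_{m-1}L)$, and it sends the image of $[S^1]\cdot z$ to that of $Fz$.
$\Box$

\begin{lemma}\label{arcs}
Let $P_\epsilon$ $(\epsilon\in\{0,1\}^N)$ be patterns that agree outside $N$
disjoint closed arcs, and whose restrictions to the $i$-th arc depend only on
$\epsilon_i$. Then $\sum(-1)^{|\epsilon|}P_\epsilon(z_1,\ldots,z_r)$ has level
$\geq N$ for all $z_1,\ldots,z_r$.
\end{lemma}
{\bf Proof:}
A small $U\in\OO_{N-1}$ misses one of the arcs. So the alternating sum of the
chain maps $C_*(\LL^r)\to C_*(L(U))$ is zero. $\Box$

\section{Trees of Chinese Characters}

Fix $n$ and $j\leq2n$. We now allow singular patterns in tree classes. Let $W_s$
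be the space of those $u\in\ev(\HH_n^j)$ that vanish on all tree classes with
more than $s$ double points in total. By Lemmas~\ref{sat} and~\ref{rot}, a tree
class with $s$ double points has level $\geq2s-j$. Together with
Proposition~\ref{span} this gives
\begin{equation}\label{filt}
0=W_{-1}\subset W_0\subset\ldots\subset W_n=\ev(\HH_n^j).
\end{equation}
The {\em symbol} $\sigma$ of $u\in W_s$ is its restriction to the tree classes
with exactly $s$ double points. It determines $u$ modulo $W_{s-1}$.

A {\em decorated tree} is a rooted tree with $j$ edges and with a Chinese
character $D_v$ at each vertex~$v$. Every leg of $D_v$ is labelled by $x$ or by
a letter $m_c$, where $c$ is a child of~$v$. Every component of $D_v$ must have
an $x$-leg. Let $N_v$, $k_v$ and $a_v$ be the numbers of trivalent vertices, of
$x$-legs and of other legs of~$D_v$. The {\em order} of $D_v$ is
\begin{equation}\label{order}
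s_v=(N_v+k_v-a_v)/2,
\end{equation}
and the order of the decorated tree is $\sum s_v$. A component without trivalent
vertices is called a {\em strut}. Every component has order $\geq0$, and an
$xx$-strut has order~$1$.

\begin{lemma}\label{symbol}
The symbol of $u\in W_s$ is equivalent to a function on the decorated trees of
order~$s$. This function satisfies (AS) and (IHX) in each $D_v$, and up to sign
it is invariant under isomorphisms of decorated trees.
\end{lemma}
{\bf Proof:}
We vary the singular pattern at one vertex and keep the others fixed. The
complement of the lateral boundaries of the cylinders has a free fundamental
group $\Pi$, with generators $g_1,\ldots,g_r$ that record the passages through
the cylinders. A singular pattern determines a chord diagram on a line whose
arcs are labelled by elements of~$\Pi$. Two singular patterns with the same
labelled chord diagram are related by isotopies and crossing changes; here we
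use that the framing numbers are even. So $\sigma$ depends only on the labelled
chord diagram. We extend it multilinearly to labels in $\Q[\Pi]$.

The $N$-th power of the augmentation ideal of $\Q[\Pi]$ is spanned by products
$(h_1-1)\cdots(h_N-1)$ with $h_i\in\Pi$. Such a label is realized by an
alternating sum as in Lemma~\ref{arcs}. The resulting combination of tree
classes has level $\geq N-j$, so $\sigma$ vanishes on it for $N>2n$. We may
therefore substitute $g_i=\exp(m_i)$. In this way $\sigma$ becomes a function of
chord diagrams with letters $m_i$ on the line. We draw each letter as an edge
from the line to a free leg labelled~$m_i$.

The relation (4T) for two chords holds for the usual reason. Moving a double
point $q$ times through $Z_i$ conjugates both ends of its chord by $\exp(qm_i)$
and does not change~$\sigma$. The coefficient of $q$ in this polynomial identity
is the relation (4T) for a chord and a letter. As in \cite{BN}, Theorem~6, the
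relation (STU) now extends $\sigma$ to all unitrivalent diagrams with free legs
$m_i$ in which every component meets the line, and the extension satisfies (AS)
and (IHX). (The same step for labels in $\Pi$ is carried out in \cite{HM}.) By
(STU) these diagrams are spanned by diagrams averaged over all orders of their
vertices on the line. We call these vertices $x$-legs. The number~(\ref{order})
is preserved by (STU), and it counts the chords when $N_v=0$. $\Box$

So far there are infinitely many decorated trees of a given order. We call a
decorated tree {\em reduced} if the following holds for every vertex $v$ and
every child $c$ of~$v$.
\begin{itemize}
\item[(i)] $D_v$ has exactly $k_c-1$ legs labelled $m_c$.
\item[(ii)] $D_c$ has at most one $xx$-strut.
\end{itemize}

\begin{prop}\label{reduced}
A symbol that vanishes on all reduced decorated trees is zero.
\end{prop}
{\bf Proof:}
We first show that every symbol vanishes when (i) fails. Apply
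Formula~(\ref{R1}) at the edge from $c$ to~$v$. Replacing $P_c$ by $\Psi P_c$
acts on diagrams as the sum over all lifts of the vertices on the line to two
consecutive copies of the line. This multiplies $D_c$ by $2^{k_c}$ (\cite{BN},
Exercise~3.14, and \cite{KSA}). Inserting $\Psi$ into the input $c$ of $P_v$
replaces $g_c$ by $g_c^2$. This multiplies $D_v$ by $2^a$, where $a$ is the
number of its legs labelled~$m_c$. Composition with $\theta^{\pm1}$ on either
side does not change labelled chord diagrams. Thus the value of $\sigma$ on our
decorated tree satisfies
$$
2\cdot2^{k_c}\,\sigma=(3+1)\cdot2^a\,\sigma.
$$
So it is zero unless $a=k_c-1$.

For (ii) write $\theta=1+\delta$, where $\delta$ is the singular pattern with
one small kink. Formula~(\ref{R2}) becomes
\begin{equation}\label{R3}
F\delta^2=2\,\delta F\delta-\delta^2F.
\end{equation}
Replacing $P_c$ by $\delta P_c$ multiplies its diagram by an isolated chord.
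Inserting $\delta$ into an input of $P_v$ gives a combination of singular
patterns with one more double point, because the result of inserting $\theta$
differs from $P_v$ by crossing changes.

Suppose that $\sigma$ vanishes on reduced trees. We prove that it vanishes on
all decorated trees by induction on $w=\sum_v{\rm depth}(v)\,s_v$, and for fixed
$w$ by induction on $\sum_vk_v$. By the first part of the proof we may assume
that, for some vertex $c$ other than the root, $D_c$ is the union of two
$xx$-struts and a diagram~$D'$. By (STU) it equals the product of $D'$ with two
isolated chords, modulo diagrams of the same order with fewer $x$-legs.
Formula~(\ref{R3}) expresses the value of $\sigma$ on this product by values on
decorated trees in which $s_c$ has decreased and the order at the parent of $c$
has increased by the same amount. These have smaller~$w$. $\Box$

\section{Counting Decorated Trees}

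Consider a Chinese character in which some disjoint cycles, called {\em wheels},
are marked. Delete the edges of the wheels, so that their vertices become
univalent. Suppose that what remains is a forest. Then we call the average of
the diagram over all cyclic orders of the vertices on each wheel a {\em standard}
element.

\begin{lemma}\label{wheels}
Every Chinese character $D$ is a linear combination of standard elements with
the same legs, the same struts and the same number of trivalent vertices. If
every component of $D$ has an $x$-leg, the same holds for these elements.
\end{lemma}
{\bf Proof:}
This is the argument of the Poincar\'e-Birkhoff-Witt theorem, applied to cycles.
Start without marked cycles. If a cycle is left after deleting the edges of the
marked ones, mark it. If none is left, consider the exchange of two neighbouring
vertices on a wheel. By (IHX) it changes the diagram by one with the same number
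of wheels and with fewer vertices on wheels. So the diagram equals a standard
element modulo such diagrams. Since the number of wheels is bounded, this
process ends. The relation (IHX) acts within one component, which gives the
remaining assertions. $\Box$

\begin{prop}\label{count}
There is a constant $C_1$ with the following property. For large $n$, and for
$s\leq n$ and $j\leq2n$, there are up to sign and isomorphism at most
$C_1^n(n/\log n)^n$ reduced decorated trees of order $s$ in which every $D_v$ is
a non-zero standard element.
\end{prop}
{\bf Proof:}
The {\em hubs} of a vertex $v$ are its children and the wheels of~$D_v$. The
{\em branches} of $v$ are the components of the forest obtained from $D_v$ by
deleting the edges of the wheels. Each leaf of a branch is an $x$-leg or is
attached to a hub, where a leg labelled $m_c$ counts as attached to~$c$. The
branches and their attachments determine $D_v$ up to sign. Let $i(\tau)$ be the
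number of leaves of the branch $\tau$ that are attached to hubs. If $i(\tau)=0$,
then $\tau$ is an $xx$-strut, because otherwise $D_v=0$ by (AS).

Let $k$ be the number of $x$-legs at the root. Condition (i) gives
$\sum_v(k_v-a_v)=k+j$. By Formula~(\ref{order}) we get
\begin{equation}\label{size}
\sum_vN_v=2s-k-j\leq2n.
\end{equation}
A branch with $l$ leaves has $l-2$ trivalent vertices, and the wheels of $D_v$
have $\sum_\tau i(\tau)-a_v$ vertices, where $\tau$ runs through the branches
of~$v$. Inserting this into Formula~(\ref{order}) we find
$s_v=\sum_\tau(i(\tau)-1)+k_v-a_v$. Let $z$ be the total number of $xx$-struts.
By condition (ii) we have $z\leq k+j$. Summing over the branches of all vertices
we obtain
\begin{equation}\label{excess}
e:=\sum_{i(\tau)\geq1}(i(\tau)-1)=s-k-j+z\leq n.
\end{equation}

Discard all struts with one leg labelled $x$ and one leg labelled by some $m_c$.
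Their numbers can be recovered from condition (i), going from the leaves of the
tree to its root. Every remaining edge of a branch ends in a trivalent vertex of
some $D_v$ or is an $xx$-strut. By~(\ref{size}) and $z\leq s$ there are at most
$7n$ such edges. There are at most $4n$ hubs.

For each $v$ form a graph by gluing the remaining branches of $v$ to one point
for each hub of~$v$. Let $\kappa$ be a component of one of these graphs that
contains $h_\kappa\geq1$ hubs, and let $e_\kappa$ be its contribution to~$e$.
Its first Betti number is $b_\kappa=e_\kappa-h_\kappa+1$. All its cycles pass
through hubs, so we can turn $\kappa$ into a tree by detaching $b_\kappa$ leaves
from their hubs. Do this for all~$\kappa$. Then join each component of the graph
of $v$ by a new edge to a point representing~$v$. If $v$ is not the root, take
for this point the hub $v$ in the graph of its parent.

The result is a single rooted tree with $O(n)$ vertices. We mark its new edges,
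the two kinds of hubs, the $x$-legs and the detached leaves. There are at most
$C_2^n$ such marked trees for some constant~$C_2$. The decorated tree is
recovered by choosing, for each detached leaf, a hub of its component~$\kappa$.
Let $h$ be the largest of the numbers $h_\kappa$ (or $1$ if there are no hubs).
By~(\ref{excess}) we have $\sum b_\kappa\leq n-h+1$. So $h\leq n+1$, and the
number of choices is at most
$$
\prod_\kappa h_\kappa^{b_\kappa}\leq h^{n-h+1}\leq(n+1)\,h^{n-h}.
$$

It remains to see that $h^{n-h}\leq(n/\log n)^n$. Write $h=yn/\log n$. For
$y\leq1$ the inequality is clear. For $y>1$ and large $n$ we have
$\log h\geq\frac12\log n$, and hence $h^{-h}\leq\exp(-yn/2)$. The inequality
then follows from $y\exp(-y/2)<1$. $\Box$

\medskip

{\bf Proof of Theorem~\ref{main}:}
The first inequality is Proposition~\ref{lower}. By Lemma~\ref{symbol},
Proposition~\ref{reduced} and Lemma~\ref{wheels}, an element of $W_s/W_{s-1}$ is
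determined by the values of its symbol on the decorated trees counted in
Proposition~\ref{count}. We sum over $0\leq s\leq n$ and $0\leq j\leq2n$ and
use~(\ref{filt}). This gives
$$
\dim\V_n\leq(n+1)(2n+1)\,C_1^n\Bigl(\frac{n}{\log n}\Bigr)^n.
$$
Since $n^n\leq3^nn!$, the second inequality follows. $\Box$
}

\end{document}
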